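\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{step}{Step}

\begin{document}
\title[Integral variations on degenerating Riemann surfaces]{Integral variations of Hodge structure on degenerating Riemann surfaces}
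\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a compactness theorem for the monodromy of integral variations of Hodge structure on a one-parameter family of Riemann surfaces which acquires nodes. We deduce that Deligne's finiteness theorem holds uniformly in every algebraic family over a curve, and that Simpson's nonabelian Hodge locus of a projective family over a curve is algebraic. No condition is imposed on the rank, the Hodge numbers or the monodromy group.
\end{abstract}

\maketitle

\section{Introduction}

On a compact Riemann surface, the solutions of Hitchin's equations
\begin{equation}\label{eq:hitchin}
F_A+[\Phi\wedge\Phi^*]=0,\qquad \bar\partial_A\Phi=0
\end{equation}
which are fixed, up to gauge, by the rotations $\Phi\mapsto e^{i\vartheta}\Phi$ are the polarized complex variations of Hodge structure \cite{hi87,si92}. We call these simply \emph{variations}, on a base of any dimension. A variation is \textbf{integral} if its local system is the complexification of a local system of free abelian groups. Every polarizable $\Z$-variation of Hodge structure is an example. Integral variations are the nonabelian counterpart of integral Hodge classes. By a theorem of Deligne \cite{de87}, only finitely many local systems of a given rank on a fixed smooth algebraic variety underlie one.
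\medskip\\
Now let the variety move in an algebraic family $f\colon X\to S$. Local systems can be transported from fibre to fibre, but the property of underlying a variation depends on the complex structure. Deligne asked whether his theorem holds uniformly: do the integral variations of rank $n$ on all the fibres together give only finitely many local systems, up to the action of $\pi_1(S)$ \cite[Question 3.13]{de87}? For projective $f$, Simpson introduced the \textbf{nonabelian Hodge locus}, or Noether--Lefschetz locus,
\[
\NL_n=\{(s,V)\mid V\text{ underlies an integral variation of rank $n$ on }X_s\},
\]
where $V$ is taken up to isomorphism of complex local systems. He showed that it is a complex analytic space, proper over $S$, which maps analytically to the relative moduli spaces $M_{\mathrm{dR}}(X/S)$ of flat bundles and $M_{\mathrm{Dol}}(X/S)$ of Higgs bundles. He conjectured that $\NL_n$ and both maps are algebraic \cite[\S 12]{si97}. This is the nonabelian analogue of the theorem of Cattani, Deligne and Kaplan \cite{cdk95}.
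\medskip\\
Both problems concern the behavior at infinity of $S$, and they motivated the study of degenerating families which Simpson proposed in \cite[\S 13]{si97}. The strongest result known to us is due to Engel and Tayou \cite{et23}. They settle both problems, over any base, for local systems whose algebraic monodromy group is $\Q$-anisotropic. The period map then takes values in a compact quotient, and no monodromy transformation is a nontrivial unipotent. On the analytic side, Swoboda \cite{sw17} constructs solutions of Eq.\ \eqref{eq:hitchin} on a degenerating surface by gluing, and leaves the converse question of compactness to later work. His Higgs fields have nonzero semisimple residues at the nodes. The Higgs field of a variation is nilpotent, so we are in the opposite regime.
\medskip\\
We answer Deligne's question and prove Simpson's conjecture for all families over a curve, with no assumption on the monodromy.

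\begin{theorem}[Finiteness and algebraicity]\label{thm:main}
Let $S$ be a smooth connected complex algebraic curve. Let $f\colon X\to S$ be a smooth quasi-projective morphism with connected fibres which is a topological fibre bundle. Fix $s_0\in S$ and $n\ge1$.
\begin{itemize}
\item[(i)] The local systems of rank $n$ on $X_{s_0}$ which underlie an integral variation after transport to some fibre form finitely many orbits under $\pi_1(S,s_0)$.
\item[(ii)] If $f$ is projective, then $\NL_n$ is the disjoint union of a finite set and a finite \'etale cover of $S$. Its maps to $M_{\mathrm{dR}}(X/S)$ and $M_{\mathrm{Dol}}(X/S)$ are algebraic.
\end{itemize}
\end{theorem}

The local systems in (i) are semisimple, so by the Jordan--Zassenhaus theorem the statement also holds for isomorphism classes over $\Z$. By (ii), outside finitely many fibres every integral variation of rank $n$ has finite orbit under $\pi_1(S)$ and stays a variation on all fibres. Suppose for instance that the fibres are closed curves of genus $g$ and that the image of $\pi_1(S)$ has finite index in the mapping class group. If $n<\sqrt{g+1}$, then local systems with finite orbit have finite monodromy \cite{ll24}. Hence only finitely many fibres carry an integral variation of rank $n$ with infinite monodromy. Over a base of higher dimension we obtain the following.

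\begin{corollary}\label{cor:divisors}
Let $X\to S$ be a smooth projective family with connected fibres over a smooth connected quasi-projective variety. Let $Y\subset S$ be the image of those components of $\NL_n$ whose dimension is less than $\dim S$. Then $Y$ has finitely many irreducible components of codimension one, and they are algebraic.
\end{corollary}

Here is the plan of the proof. By the Lefschetz theorem it suffices to treat Riemann surfaces with necks of length $2L\to\infty$, and to bound the traces of the monodromy. Deligne's argument, which rests on the Schwarz lemma, does this for loops in the thick part. For a loop which crosses a neck it only gives a bound by a power of $L$. Moreover, the restriction of a variation to a thick component need not be semisimple, and its extension data are lost in the limit (\S\ref{subsect:example}). We retain them by means of a fixed variation of \emph{mixed} Hodge structure on a space of paths in that component (\S\ref{subsect:paths}). The main estimate, Proposition \ref{prop:weights}, says that a linear combination of paths of weight $m$ acts with norm $O(L^{m/2})$. Proposition \ref{prop:hodge} says that this action respects the Hodge filtrations up to an error smaller than every power of $L$. Together they show that the traces along loops through a given sequence of necks form an approximate integral Hodge class in one fixed mixed Hodge structure. Such classes are bounded (\S\ref{subsect:classes}). This yields the compactness theorem, Theorem \ref{thm:compact}, from which the results above are derived in \S\ref{subsect:global}.
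\medskip\\
Several ingredients are borrowed. The reduction to traces is Deligne's, and the decomposition into thick parts and necks was applied to this problem in \cite{et23}. The variation on paths is a truncation of Hain's relative completion \cite{ha98}. Proposition \ref{prop:hodge} is an approximate form of its universal property, which goes back to Hain and Zucker \cite{hz87}. Lemma \ref{lem:classes} is a mixed version of the one-variable argument of \cite{cdk95}.
\medskip\\
We do not prove the conjectures over bases of higher dimension, beyond Corollary \ref{cor:divisors}. The hypothesis $\dim S=1$ ensures that all necks have the same length and that the thick parts converge exponentially fast in that length. Both facts are used below.

\section{Variations of Hodge structure}

\subsection{Hitchin's equations}\label{subsect:hitchin}

Let $(E,\nabla)$ be a flat bundle with a hermitian metric over a Riemann surface. Write $\nabla=d_A+\Psi$, with $A$ unitary and $\Psi=\Phi+\Phi^*$ self-adjoint. In a coordinate $x+iy$ put $\dv\Psi=\nabla_{A,x}\Psi_x+\nabla_{A,y}\Psi_y$ and $\Delta=\partial_x^2+\partial_y^2$. Then Eq.\ \eqref{eq:hitchin} is equivalent to $\dv\Psi=0$. A nonzero local flat section $\varphi$ satisfies $d_A\varphi=-\Psi\varphi$, and therefore
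\begin{equation}\label{eq:bochner}
\begin{aligned}
d\log|\varphi|^2&=-2\,\frac{\langle\Psi\varphi,\varphi\rangle}{|\varphi|^2},\\
\Delta\log|\varphi|^2&=4\,\frac{|(\Psi\varphi)^\perp|^2}{|\varphi|^2}-2\,\frac{\langle(\dv\Psi)\varphi,\varphi\rangle}{|\varphi|^2}.
\end{aligned}
\end{equation}
Here $\perp$ denotes the component orthogonal to $\varphi$.
\medskip\\
A variation $V$, with its Hodge metric $h$, is a solution of Eq.\ \eqref{eq:hitchin} together with an orthogonal $A$-parallel decomposition $V=\bigoplus V^k$ for which $\Phi$ has degree $-1$. The hermitian form $\bigoplus(-1)^kh|_{V^k}$ is flat. The subbundles $F^k=\bigoplus_{l\ge k}V^l$ are holomorphic and \textbf{transverse}, which means that $\nabla F^k\subset F^{k-1}\otimes\Omega^1$. We use the following facts from \cite{sc73,de87,si90}; see also \cite{ss22}.
\begin{itemize}
\item[\textbf{(V1)}] On a smooth algebraic variety, a variation is a direct sum of variations with irreducible local systems. On an irreducible local system, the Hodge decomposition is unique up to a shift of the degrees.
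\item[\textbf{(V2)}] A variation of rank $n$ on a disk of radius $R$ satisfies $|\Psi|\le C(n)/R$ at the center. The curvature of the holomorphic hermitian bundle $V/F^k$ is bounded by $C(n)|\Psi|^2$.
\item[\textbf{(V3)}] On a punctured disk with coordinate $u$, if the monodromy is unipotent, the $F^k$ extend to subbundles of Deligne's canonical extension. A holomorphic section of $\gr_FV$ whose norm is bounded by a power of $|\log|u||$ extends holomorphically over $u=0$.
\end{itemize}
The Hodge degrees of an irreducible variation are consecutive. By (V1) we may thus assume, without changing the local system, that all Hodge degrees are at most $n$ in absolute value.

\subsection{The degenerating family}\label{subsect:family}

A \textbf{semistable family} is a proper holomorphic map from a smooth surface to a disk, with smooth connected fibres over $t\neq0$ and a reduced nodal fibre over $t=0$. The central fibre is allowed to be smooth. We remove finitely many disjoint sections, possibly none, and denote the resulting fibres by $\Sigma_t$. After rescaling $t$, the family is given near each node by $uw=t$ with $|u|,|w|\le1$. Along each removed section we choose a fibre coordinate $u$, $|u|\le1$, which vanishes on it. We write
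\[
t=e^{4\pi i\zeta},\qquad 0\le\operatorname{Re}\zeta\le1,\qquad L=\operatorname{Im}\zeta,
\]
and identify the fundamental groups of the $\Sigma_t$ by transport within this half-strip.
\medskip\\
Let $T$ be a connected component of the complement of the nodes in $\Sigma_0$. It is a smooth algebraic curve. Each of its ends has one of the above coordinates, which we write as $u=e^{2\pi i(x+iy)}$. Let $T(R)$ be the compact surface obtained by removing $\{y>R\}$ from every end, and fix a base point $p$ in the interior of $T(1)$. For small $t$ there is a smooth immersion
\[
T(3L/2)\longrightarrow\Sigma_t
\]
which is $u\mapsto u$ on $\{y\ge1\}$, and which on $T(1)$ is holomorphic up to an error $O(t)$ in every $C^k$ norm. We use it to pull objects back to $T(3L/2)$. The neck of $\Sigma_t$ at a node is the cylinder $\{0<y<2L\}$. Its \textbf{midpoint} $u=w=e^{2\pi i\zeta}$ is the point $x+iy=\zeta$ of both adjacent ends.
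\medskip\\
Up to the end of \S\ref{subsect:compact} we fix a sequence $t_\nu\to0$, $t_\nu\ne0$, and integral variations $V_\nu$ of rank $n$ on $\Sigma_{t_\nu}$. We assume that their monodromy, on a suitable lattice, is \textbf{trivial modulo $3$}. We drop the index $\nu$ and pass to subsequences freely. Constants $C$ do not depend on $\nu$. A quantity is \textbf{negligible} if it is $O(L^{-c})$ for every $c>0$.

\begin{lemma}\label{lem:limit}
We have $|\Psi|\le C$ on $T(1)$, and $|\Psi|\le C/y$ for $1\le y\le 3L/2$ on each end. Along a subsequence, $V$ converges smoothly on compact subsets of $T$ to a variation $V_\infty$ with unipotent monodromy around the ends. The semisimplification of the local system $V|_{T(3L/2)}$ is isomorphic to $V_\infty$.
\end{lemma}

\begin{proof}
The bounds follow from (V2); on an end we use a disk of radius $y/3$ in the universal cover. By Eq.\ \eqref{eq:hitchin} the curvature $F_A$ is locally bounded. Uhlenbeck compactness and elliptic regularity give the limit, together with its parallel Hodge decomposition. The character of a representation of $\pi_1(T,p)$ of rank $n$ is determined by its values on a fixed finite set \cite{pr76}. For $V$ these values are integers and converge. So $V$ and $V_\infty$ eventually have the same character, and $V_\infty$ is semisimple by (V1).

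By the first identity in Eq.\ \eqref{eq:bochner}, the eigenvalues of the monodromy of $V_\infty$ around an end have modulus $e^{O(1/y)}$ for every $y$, hence modulus $1$. They are the eigenvalues of an integral matrix $1+3B$. The eigenvalues of $B$ thus have modulus at most $2/3$. Since $B$ is integral, they vanish.
\end{proof}

\subsection{Mixed variations}\label{subsect:mixed}

By a \textbf{mixed variation} $\cG$ on $T$ we mean an admissible, graded-polarizable variation of rational mixed Hodge structure with unipotent monodromy around the ends. Its filtrations are $W$ and $F$, and we abbreviate $\Gr_w=\Gr^W_w\cG$. The following facts are contained in \cite{zu79,sz85,sa90}; for (M3) see also \cite{ch89}.
\begin{itemize}
\item[\textbf{(M1)}] The groups $H^k(\cG)=H^k(T,\cG)$ and $H^k_c(\cG)$ carry functorial mixed Hodge structures. Connecting homomorphisms and the maps $H^k_c\to H^k$ and $H^0(\cG)\to\cG_p$ are morphisms. If $\cG$ has weights in $[a,b]$, then $H^1$ has weights $\ge a+1$ and $H^1_c$ has weights $\le b+1$. If $\cG$ is pure of weight $w$, then so is $H^0$, and the kernel of $H^1_c\to H^1$ has weights $\le w$.
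\item[\textbf{(M2)}] The Hodge spectral sequence degenerates. In particular $\gr^j_FH^0(\cG_\C)$ is the space of holomorphic sections of $\gr_F^j$ of the canonical extension of $\cG$ which are annihilated by the Higgs field $\gr_F\nabla$.
\item[\textbf{(M3)}] With the middle term formed in the category of mixed variations, there is an exact sequence
\[
\qquad 0\to\Ext^1_{\mathrm{MHS}}(\Q,H^0(\cG))\to\Ext^1(\Q,\cG)\to\Hom_{\mathrm{MHS}}(\Q,H^1(\cG))\to0 .
\]
\item[\textbf{(M4)}] Let $G$ be the space of multivalued flat sections over an end. Sections of $\cG_\C$ are functions $s$ of $z=x+iy$ with values in $G_\C$ and $s(z+1)=e^Ns(z)$, where $N$ is rational and nilpotent. The space $G$ carries the limit mixed Hodge structure $(M,F_\infty)$, which is compatible with tensor operations. The operator $N$ has type $(-1,-1)$, the $W_wG$ are substructures, and $H^0(\cG)\to G$ is a morphism. The filtration $M$ induces on $\Gr^W_wG$ the monodromy filtration of $N$ centered at $w$. If $a_\alpha\in F_\infty^{k_\alpha}$ is a basis adapted to $F_\infty$, there is a holomorphic frame adapted to $F$ of the form
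\begin{equation}\label{eq:frame}
\tilde a_\alpha(z)=e^{zN}(a_\alpha+O(u))\in F^{k_\alpha}.
\end{equation}
\end{itemize}

\subsection{The local model}\label{subsect:model}

We call a sequence of hermitian flat bundles over cylinders $\{1\le y\le R\}$ \textbf{controlled} if
\[
|\Psi|\le C/y\qquad\text{and}\qquad\iint y\,|\dv\Psi|\,dx\,dy\le C .
\]
The length $R$ may depend on $\nu$. This property passes to duals and tensor products. By Lemma \ref{lem:limit} the Hodge metric of $V$ is controlled on every end.

\begin{lemma}\label{lem:cylinder}
A flat section $\varphi$ of a controlled bundle satisfies
\[
\sup_{1\le y\le R}|\varphi|\le C\sup_{y=1}|\varphi| .
\]
\end{lemma}

\begin{proof}
Let $\varphi\ne0$. Put $\ell(y)=\int_0^1\log|\varphi|^2\,dx$ and $g(y)=2\int_0^1|\dv\Psi|\,dx$. By Eq.\ \eqref{eq:bochner}, $\log|\varphi|^2-\ell$ is bounded, $\ell'(R)\le C/R$, and $\ell''\ge-g$. Hence $\ell'(y)\le C/R+\int_y^Rg$. Integrating once more gives $\ell(y)-\ell(1)\le C+\int_1^Rs\,g(s)\,ds\le C$.
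\end{proof}

We now put a family of controlled metrics on a fixed mixed variation $\cG$. Consider an end. Deligne's splitting of $(M,F_\infty)$ gives a grading $G_\C=\bigoplus G_m$ of $M$. It is respected by morphisms and by $W$, and $N$ has degree $-2$. Splitting $W$ on each $G_m$ we obtain
\[
G_\C=\bigoplus G_{w,m},\qquad N=\sum_{j\ge0}N_j,\qquad N_jG_{w,m}\subset G_{w-j,m-2}.
\]
Let $H$ act by $m-w$ on $G_{w,m}$. By (M4), $H$ and $N_0$ belong to an $\mathfrak{sl}_2$-triple on each $\Gr^W_wG_\C$. We can therefore choose a hermitian product for which the $G_{w,m}$ are orthogonal and $[N_0^*,N_0]=H$. For a parameter $\Lambda\ge1$ we describe a section $s$ by the periodic function $c$ with components
\begin{equation}\label{eq:coordinates}
c_{w,m}=\Lambda^{w/2}y^{(m-w)/2}(e^{-xN}s)_{w,m},
\end{equation}
and we set $|s|_\Lambda=|c|$. In these coordinates
\begin{equation}\label{eq:model}
\nabla=d+\frac{\hat N(y)}y\,dx-\frac H{2y}\,dy,\qquad \hat N(y)=\sum_{j\ge0}\Big(\frac y\Lambda\Big)^{j/2}N_j .
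\end{equation}
For $y\le\Lambda$ it follows that $|\Psi|\le C/y$ and
\[
\dv\Psi=\frac{H+[\hat N,\hat N^*]}{2y^2}=O(y^{-3/2}\Lambda^{-1/2}).
\]
Thus \emph{the metric $|\cdot|_\Lambda$ is controlled on $\{1\le y\le\Lambda\}$}.
\medskip\\
On the ends this metric has the form $|s|_\Lambda^2=\sum_w\Lambda^w|s_w|^2$, for a smooth splitting of $W$ and metrics on the $\Gr_w$ which do not depend on $\Lambda$. We extend these data over $T(1)$ and define $|\cdot|_\Lambda$ there by the same formula. On a bundle of homomorphisms we use the induced splittings and metrics. We record one consequence of (M1) and (M4):
\begin{equation}\label{eq:fixed}
\text{on each end, }H^0(\Gr_w)_\C\text{ is contained in }G_{w,w}\subset\Gr_w^WG_\C .
\end{equation}

\subsection{Guiding example: the Legendre family}\label{subsect:example}

Let $E$ be the rank two variation of the Legendre family of elliptic curves over $\mathbb P^1\setminus\{0,1,\infty\}$. On the curve $\{uw=t,\ u\ne1\ne w\}$ consider $V=u^*E\oplus w^*E$, and let $T$ be the component with coordinate $u$. There the period of $w^*E$ is $(\pi i)^{-1}\log(t/16u)+o(1)$, and its imaginary part is $4L-2y+O(1)$. The restriction of $w^*E$ to $T(L)$ is a nontrivial extension of two trivial local systems. The logarithm $N$ of its monodromy is a fixed integral matrix, but has Hodge norm of order $L^{-1}$. So the limit $V_\infty=u^*E\oplus\C^2$ does not see the extension. Its size is $L^{m/2}$, where $m=-2$ is the weight of $N$. The next section shows that the corresponding upper bound always holds.

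\section{Estimates for parallel transport}

We fix a component $T$ and put $\Gamma=\pi_1(T,p)$. Everything in this section applies equally to $V$ and to its dual $V^*$.

\subsection{The variation of paths}\label{subsect:paths}

Let $J\subset\Q[\Gamma]$ be the annihilator of $V_\infty\oplus V_\infty^*$. For $r\ge1$, let $\cA_r$ be the local system on $T$ with monodromy $\Q[\Gamma]/J^r$. Its fibre at $q$ is spanned by the homotopy classes of paths from $p$ to $q$. We set
\[
\cB=\cA_1,\qquad\cA=\cA_n .
\]
By Lemma \ref{lem:limit}, $J^n$ annihilates $V$ and $V^*$. Parallel transport therefore defines linear maps
\[
\rho\colon\cA_{\C,q}\to\Hom(V_p,V_q).
\]
The flat homomorphisms $\varphi\colon\cA_\C\to V$ are the maps $a\mapsto\rho(a)v$ with $v=\varphi(1)\in V_p$.

\begin{proposition}\label{prop:paths}
The local system $\cB$ carries a polarizable rational variation of Hodge structure of weight $0$. As variations, $V_\infty$ and $V_\infty^*$ are direct summands of sums of copies of $\cB_\C$ with shifted Hodge degrees. The local system $\cA$ carries a mixed variation with weights $\le0$, with $\Gr^W_0\cA=\cB$, and with $1\in F^0\cA_p$. Evaluation at $1$ is an isomorphism of Hodge structures
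\begin{equation}\label{eq:evaluation}
H^0(\cA^*\otimes\cB)\longrightarrow\cB_p .
\end{equation}
\end{proposition}

\begin{proof}
This is essentially contained in \cite{ha98}; we give the construction. The local system $V_\infty$ is defined over $\Q$, because it is the semisimplification of $V$. Hence $\cB_\C=\bigoplus_U\Hom(U_p,U)$, where $U$ runs over the distinct irreducible summands of $V_\infty\oplus V^*_\infty$. By (V1) the right-hand side has a canonical Hodge decomposition, and complex conjugation reverses its degrees. Let $b\mapsto b^\dagger$ reverse paths. The trace of $b^\dagger a$ on $V_\infty\oplus V_\infty^*$ is a flat rational form in $a$ and $b$. It is a polarization, since $\bar a^\dagger$ acts on each $U$ as the adjoint of $a$ for the flat hermitian form. This proves the assertions on $\cB$, and $1\in\cB_p$ has type $(0,0)$.

Suppose that $\cA_r$ has been made into a mixed variation of the required kind. Let $\cK$ be the kernel of $\cA_{r+1}\to\cA_r$, and put $P=H^1(\cA_r^*\otimes\cB)$. By (M1), $P$ has weights $\ge1$. It is a module over $D=H^0(\cB^*\otimes\cB)$, which is a semisimple algebra in Hodge structures of weight $0$. The module $\Q[\Gamma]$ is free and $J$ annihilates $\cB$, so the connecting map $\Hom_\Gamma(\cK,\cB)\to P$ is an isomorphism. Since $\cK$ is a module over the semisimple algebra $\Q[\Gamma]/J$, it follows that
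\[
\cK=\Hom_D(P,\cB)\subset P^*\otimes\cB .
\]
This makes $\cK$ a mixed variation with weights $\le-1$. The class of the extension $\cA_{r+1}$ in $H^1(\cA_r^*\otimes\cK)=\Hom_D(P,P)$ is the identity, which is a Hodge class. By (M3), $\cA_{r+1}$ underlies an extension of mixed variations.

Evaluation at $1$ identifies the mixed Hodge structures $H^0(\cA_r^*\otimes\cK)$ and $\cK_p$. By (M3) we can therefore modify the extension so that its fibre at $p$ splits over $\Q\cdot1$. Then $F^0$ contains an element $1+\kappa$ with rational $\kappa\in\cK_p$. Right multiplication by $1+\kappa$ is an automorphism of the local system $\cA_{r+1}$ which induces the identity on $\cK$ and $\cA_r$. Pulling back by it we achieve $1\in F^0$, which completes the induction. Finally, the map \eqref{eq:evaluation} is a bijective morphism.
\end{proof}

Note that $\cA$ and $\cB$ do not depend on $\nu$.

\subsection{Approximate semisimplicity}

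We give $\cB_\C$ the metric of \S\ref{subsect:model}. As $\cB$ is pure of weight $0$, it is independent of $\Lambda$.

\begin{lemma}\label{lem:split}
There are smooth bundle maps $r\colon V\to\cB_\C^{\oplus n}$ over $T(L)$ such that $|r(v)|\ge|v|/C$ for $v\in V_p$ and
\[
|r|+|\nabla r|\le C,\qquad\int_{T(L)}|\nabla r|^2\le\frac CL .
\]
\end{lemma}

\begin{proof}
Choose a Jordan--H\"older filtration of the local system $V|_{T(L)}$. Let $\pi$ be the orthogonal projection onto one of its steps, and let $\varphi$ be a local flat generator of the determinant of that step. By Eq.\ \eqref{eq:bochner}, applied to an exterior power of $V$ and to the conformal structure of $\Sigma_t$,
\[
\Delta\log|\varphi|^2=4\,|(1-\pi)\Psi\pi|^2 .
\]
The $1$-form $d\log|\varphi|^2$ is globally defined, and it is $O(1/L)$ on the boundary of $T(L)$. Stokes' theorem gives $\int_{T(L)}|(1-\pi)\Psi\pi|^2\le C/L$.

Identify $V$ with the associated graded bundle $V'$ by the orthogonal splitting. The two flat connections are related by $\nabla=\nabla'+\eta$, where $\eta$ is strictly block triangular. The off-diagonal part of $\Psi$ is $\frac12(\eta+\eta^*)$, so
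\begin{equation}\label{eq:eta}
|\eta|\le C|\Psi|,\qquad\int_{T(L)}|\eta|^2\le C/L .
\end{equation}
The self-adjoint part $\Psi'$ of $\nabla'$ is the block diagonal part of $\Psi$. The block diagonal part of the equation $\dv\Psi=0$ gives $|\dv\Psi'|\le C|\eta|^2$. Hence $V'$ is controlled on $\{1\le y\le L\}$.

In orthonormal bases of $V_p$ adapted to the filtration, the monodromy of $V'$ converges to an associated graded of the semisimple representation $V_\infty$. So the sequence and its limit lie in one conjugacy class, that of $V_\infty$. The orbit map of $\GL_n(\C)$ onto this class is open. We can thus choose flat embeddings $r\colon V'\to\cB_\C^{\oplus n}$ which converge at $p$ to an injective map. They are bounded on $T(1)$, and then on $T(L)$ by Lemma \ref{lem:cylinder}. As a map defined on $V$, $r$ satisfies $\nabla r=-r\eta$. The lemma now follows from Eq.\ \eqref{eq:eta}.
\end{proof}

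\subsection{The weight estimate}

\begin{proposition}\label{prop:weights}
Every flat homomorphism $\varphi\colon\cA_\C\to V$ satisfies
\[
\sup_{T(L)}|\varphi|_L\le C\,|\varphi(1)| .
\]
In particular, let $a$ be a fixed multivalued flat section of $\cA$ over an end, and suppose that $a\in M_m$. Then at the point $\zeta$ of that end,
\begin{equation}\label{eq:weights}
|\rho(a)|\le C\,L^{m/2}.
\end{equation}
\end{proposition}

\begin{proof}
The second assertion follows from the first by Eq.\ \eqref{eq:coordinates} with $y=\Lambda=L$. For any $1\le\Lambda\le L$, the connection on $\Hom(\cA_\C,V)$ has bounded coefficients on $T(1)$ in $|\cdot|_\Lambda$-orthonormal frames. Together with Lemma \ref{lem:cylinder} this gives
\begin{equation}\label{eq:sup}
\sup_{T(\Lambda)}|\varphi|_\Lambda\le C\,|\varphi_p|_\Lambda .
\end{equation}
So it suffices to show that $|\varphi_p|_L\le C|\varphi(1)|$. Suppose instead that the quotient $|\varphi_p|_L/|\varphi(1)|$ tends to infinity for some sequence $\varphi$. At $p$ the norms $|\cdot|_L$ and $|\cdot|_\Lambda$ differ at most by a fixed power of $L/\Lambda$. Letting $L/\Lambda$ grow slowly enough and rescaling $\varphi$, we arrange that
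\[
\Lambda\to\infty,\qquad\Lambda/L\to0,\qquad|\varphi_p|_\Lambda=1,\qquad\varphi(1)\to0 .
\]
Let $\cG=\cA^*\otimes\cB$. This is a fixed mixed variation with weights $\ge0$. By Lemma \ref{lem:split} and Eq.\ \eqref{eq:sup}, one of the $n$ components of $r\circ\varphi$ is a section $s$ of $\cG_\C$ with
\begin{equation}\label{eq:almostflat}
|s_p|_\Lambda\ge\frac1C,\qquad\sup_{T(\Lambda)}|s|_\Lambda\le C,\qquad\int_{T(\Lambda)}|\nabla s|^2_\Lambda\le\frac CL,
\end{equation}
and with $|\nabla s|_\Lambda\le C$ and $s(1)\to0$. We derive a contradiction in three steps.

\begin{step}
\emph{The limit on the thick part.} In the chosen splitting of $W$, write the connection of $\cG$ as $\nabla^{\mathrm{gr}}+\sum_{j\ge1}\xi_j$, where $\xi_j$ lowers the weight by $j$. Put $\hat s_w=\Lambda^{w/2}s_w$. By Eq.\ \eqref{eq:almostflat},
\begin{equation}\label{eq:thick}
\nabla^{\mathrm{gr}}\hat s_w+\sum_{j\ge1}\Lambda^{-j/2}\xi_j\hat s_{w+j}=O(L^{-1/2})\quad\text{in }L^2(T(1)).
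\end{equation}
The $\hat s_w$ are bounded in $C^1$. Along a subsequence they converge uniformly on $T(1)$ to flat sections $\sigma_w\in H^0(\Gr_w)_\C$, not all zero. We have $\sigma_0(1)=0$, and so $\sigma_0=0$, because $\Gr_0=\cB^*\otimes\cB$ and $1$ generates $\cB$. Fix $k\ge1$ with $\sigma_k\neq0$.

Take $w=k-1$ in Eq.\ \eqref{eq:thick} and multiply by $\Lambda^{1/2}$. Since $\Lambda/L\to0$, the closed form $\xi_1\sigma_k$ is an $L^2$ limit of $\nabla^{\mathrm{gr}}$-exact forms on $T(1)$. By Poincar\'e duality it is exact. Let
\[
o\in H^1(W_{k-1}\cG)_\C
\]
be the image of $\sigma_k$ under the connecting homomorphism. We have shown that $o$ maps to zero in $H^1(\Gr_{k-1})_\C$.
\end{step}

\begin{step}
\emph{The class $o$ vanishes on every end.} Let $c(y)$ be the mean over $x$ of the coordinates \eqref{eq:coordinates} of $s$. It is bounded on $[1,\Lambda]$. By Eqs.\ \eqref{eq:model} and \eqref{eq:almostflat},
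\begin{equation}\label{eq:ode}
\int_1^\Lambda\Big(\Big|c'-\frac H{2y}c\Big|^2+\frac{|\hat N(y)c|^2}{y^2}\Big)\,dy\le\frac CL .
\end{equation}
Hence there is $y_*\in[\Lambda/2,\Lambda]$ with $|\hat N(y_*)c(y_*)|^2\le C\Lambda/L$. Let $\psi$ and $\kappa\in[\frac12,1]$ be the limits of $c(y_*)$ and $y_*/\Lambda$. Then
\begin{equation}\label{eq:kernel}
\sum_j\kappa^{j/2}N_j\psi=0 .
\end{equation}
For $m\le w$ the eigenvalue of $H$ on $G_{w,m}$ is nonpositive. Variation of constants, Eq.\ \eqref{eq:ode} and the Cauchy--Schwarz inequality then give
\[
c_{w,m}(y_*)=y_*^{(m-w)/2}c_{w,m}(1)+O\big((\Lambda/L)^{1/2}\big).
\]
In view of \eqref{eq:fixed}, we conclude that $\psi_{w,w}=\sigma_w$, and that $\psi_{w,m}=0$ for $m<w$. So the vector
\[
\sum_w\kappa^{(w-k)/2}\psi_{w,k}
\]
lies in $W_kG_\C$ and lifts $\sigma_k$. It is annihilated by $N$, by the component of Eq.\ \eqref{eq:kernel} in $G_{k-2}$. Thus $\sigma_k$ lifts to a flat section of $W_k\cG_\C$ over the end.
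\end{step}

\begin{step}
\emph{Comparison of weights.} Let $P$ be the kernel of the composition
\[
H^1_c(W_{k-1}\cG)\to H^1_c(\Gr_{k-1})\to H^1(\Gr_{k-1}).
\]
The kernel of the first map is a quotient of $H^1_c(W_{k-2}\cG)$. By (M1), the kernels of both maps have weights $\le k-1$, and hence so has $P$. By Step 2 the class $o$ comes from cohomology with compact support. By Step 1 it then comes from $P_\C$. It also comes from $H^0(\Gr_k)_\C$, which is pure of weight $k$. A substructure with weights $\le k-1$ and a pure substructure of weight $k$ intersect trivially. Therefore $o=0$.

It follows that $\sigma_k$ is in the image of $H^0(W_k\cG)_\C\to H^0(\Gr_k)_\C$. By \eqref{eq:evaluation} the source of this morphism is pure of weight $0$, while the target has weight $k\ge1$. Hence $\sigma_k=0$, contrary to the choice of $k$.\qedhere
\end{step}
\end{proof}

\subsection{The Hodge filtration}

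\begin{proposition}\label{prop:hodge}
Let $\tilde a_\alpha\in F^{k_\alpha}$ be the frame \eqref{eq:frame} of $\cA$ over an end. Then the distance from $\rho(\tilde a_\alpha(\zeta))$ to $F^{k_\alpha}\Hom(V_p,V_\zeta)$ is negligible.
\end{proposition}

\begin{proof}
Let $\varphi\colon\cA_\C\to V$ be flat, with $\varphi(1)$ a unit vector in $F^kV_p$. We must show that $\varphi(\tilde a_\alpha(\zeta))$ is negligible modulo $F^{k+k_\alpha}$. Fix a metric on $\cA_\C$. Splitting the Hodge filtrations orthogonally, write $\varphi=\sum\varphi^l$, and put
\[
\epsilon_j=\sup_{T(1)}\Big|\sum_{l<j}\varphi^l\Big| .
\]
On compact subsets of $T$, $\varphi$ is bounded with all its derivatives.

\setcounter{step}{0}
\begin{step}
\emph{Propagation along an end.} The image $s$ of $\varphi(\tilde a_\alpha)$ in $V/F^{j+k_\alpha}$ is holomorphic. By (V2) and Lemma \ref{lem:limit}, the curvature of this bundle is $O(y^{-2})$. So $\log|s|-C\log y$ is subharmonic for a suitable $C$. We have $|s|\le C\epsilon_j$ at $y=1$. At $y=3L/2$ we have $|s|\le L^C$, because flat sections of $V$ grow at most polynomially in $y$ by Eq.\ \eqref{eq:bochner}. The maximum principle gives
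\begin{equation}\label{eq:threecircles}
|s|\le C\,y^C\,\epsilon_j^{\,1-\beta}L^{C\beta},\qquad\beta=\frac{y-1}{3L/2-1}.
\end{equation}
At $y=L$ we have $\beta\le2/3$. It therefore suffices to prove that $\epsilon_k$ is negligible.
\end{step}

\begin{step}
\emph{The leading error term.} Suppose that $\epsilon_k$ is not negligible. We have $\epsilon_j=0$ for $j$ below a fixed bound. So along a subsequence there are $j<k$ and $c>0$ such that $\epsilon_j$ is negligible and $\epsilon_{j+1}\ge L^{-c}$.

By Eq.\ \eqref{eq:threecircles}, the $\varphi^l$ with $l<j$ are negligible on compact subsets of $T$. By interpolation, so are their derivatives. For fixed $y$ we have $\beta\log L\to0$. Hence Eq.\ \eqref{eq:threecircles}, with $j+1$ in place of $j$, shows that $\varphi^j/\epsilon_{j+1}$ is bounded on compact subsets.

Now consider the $(0,1)$-part of degree $j$ and the $(1,0)$-part of degree $j-1$ of the equation $\nabla\varphi=0$. The Hodge filtrations are holomorphic and transverse, and the complex structures of $T$ and $\Sigma_t$ differ by a negligible amount. It follows that $\bar\partial\varphi^j$ and $(\gr_F\nabla)\varphi^j$ are negligible, where $\varphi^j$ is viewed as a section of $\gr^j_F$. Thus $\varphi^j/\epsilon_{j+1}$ subconverges locally uniformly to a nonzero holomorphic section $\psi$ of $\gr_F^j\Hom(\cA_\C,V_\infty)$ which is annihilated by the Higgs field. Since $1\in F^0$ and $\varphi(1)\in F^{j+1}$, we have $\psi(1)=0$. By Eq.\ \eqref{eq:threecircles}, $|\psi(\tilde a_\alpha)|\le Cy^C$ on every end. So $\psi$ extends to the canonical extension by (V3).
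\end{step}

\begin{step}
\emph{No such $\psi$ exists.} By Proposition \ref{prop:paths} we may replace $V_\infty$ by $\cB_\C$, shifting $j$ if necessary. By (M2), $\psi$ is then a nonzero element of $\gr^j_FH^0(\cA^*\otimes\cB)_\C$ in the kernel of evaluation at $1$. This is impossible, because \eqref{eq:evaluation} is an isomorphism of Hodge structures.\qedhere
\end{step}
\end{proof}

\section{Compactness theorem}

\subsection{Approximate Hodge classes}\label{subsect:classes}

\begin{lemma}\label{lem:classes}
Let $(K,M,F)$ be a fixed rational mixed Hodge structure with a lattice $K_\Z$ and a rational endomorphism $N$ of type $(-1,-1)$. Let $\tau\in K_\Z\cap M_0K$ be a sequence which is bounded modulo $M_{-1}K$. Suppose that the distance from $e^{-\zeta N}\tau$ to $F^0$ is negligible. Then $\tau$ is bounded, and eventually $N\tau=0$.
\end{lemma}

\begin{proof}
We may assume that $K=M_0K$. There is a real operator $\delta$ which lowers $M$ by $2$ and commutes with $N$, such that $(M,e^{-i\delta}F)$ is split over $\R$ \cite[Proposition 2.20]{cks86}. Thus $K_\R=\bigoplus_{k\ge0}K_{-k}$ is a sum of pure real Hodge structures with Hodge filtration $\tilde F=e^{-i\delta}F$, and $N\colon K_{-k}\to K_{-k-2}$ has type $(-1,-1)$. Let $\sigma=\sum\sigma_{-k}$ be the real vector $e^{-(\operatorname{Re}\zeta)N}\tau$. Up to a negligible error,
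\begin{equation}\label{eq:class}
e^{-i(LN+\delta)}\sigma\in\tilde F^0 .
\end{equation}

The component $\sigma_0$ takes finitely many values. By \eqref{eq:class} it eventually has type $(0,0)$. The component of weight $-2$ of \eqref{eq:class} says that $\sigma_{-2}-iLN\sigma_0$ is bounded modulo $\tilde F^0$. Project to type $(-1,-1)$ and take the imaginary part. This shows that $LN\sigma_0$ is bounded, so eventually $N\sigma_0=0$.

We now show by induction that $\sigma_{-k}$ is bounded and $N\sigma_{-k}$ is negligible. Let $k\ge1$, and assume this for all $j<k$. Let $b$ be the component of weight $-k$ of $e^{-i\delta}\sum_{j<k}\sigma_{-j}$. Then $b$ is bounded and $Nb$ is negligible. In the component of weight $-k$ of \eqref{eq:class}, every term which involves $N$ is negligible. Hence, up to negligible errors,
\[
\sigma_{-k}+b\in\tilde F^0,\qquad N\sigma_{-k}\in\tilde F^{-1}.
\]
The space $\tilde F^0$ contains no nonzero real vector of weight $-k\le-1$. Likewise $\tilde F^{-1}$ contains none of weight $-k-2\le-3$. This completes the induction. So $\tau$ is bounded and $N\tau\to0$. Since $N\tau$ lies in a fixed lattice, it eventually vanishes.
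\end{proof}

\subsection{Bounding the traces}\label{subsect:compact}

\begin{theorem}[Compactness theorem]\label{thm:compact}
Let $V_\nu$ be integral variations of rank $n$, with monodromy trivial modulo $3$, on the fibres $\Sigma_{t_\nu}$ of a semistable family, where $t_\nu\to0$ and $t_\nu\ne0$. Identify the fundamental groups as in \S\ref{subsect:family}. Then along a subsequence the local systems $V_\nu$ are all isomorphic. Their isomorphism class is fixed by the square of the monodromy of the family.
\end{theorem}

\begin{proof}
Pass to a subsequence for which Lemma \ref{lem:limit} holds on every component $T$, and fix a loop $\gamma$ in the fibre. If $\gamma$ lies in a single component, then its trace is constant, and its free homotopy class is fixed by the monodromy. Otherwise $\gamma$ is freely homotopic to a succession of paths
\[
a_1,\ b_1^{-1},\ a_2,\ b_2^{-1},\ \dots,\ a_l,\ b_l^{-1}.
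\]
Here $a_j$ runs in a component $T_j$ from its base point to the midpoint of a neck. The path $b_j$ runs in the component $T_{j+1}$ on the other side of that neck, from its base point to the same midpoint, and $T_{l+1}=T_1$. We regard $a_j$ and $b_j$ as multivalued flat sections of the path variations of $T_j$ and $T_{j+1}$ over the respective ends. As such they do not depend on $\nu$.

Let $G$ be the tensor product of these $2l$ spaces of multivalued flat sections. It carries the product $(M,F_\infty)$ of the limit mixed Hodge structures and the sum $N$ of the monodromy logarithms. Let $\rho^\vee$ denote parallel transport in $V^*$. Evaluating all sections at the midpoints, define $\tau\in G^*$ by
\[
\tau(a_1'\otimes b_1'\otimes\dots\otimes a_l'\otimes b_l')=\Tr\big(\rho^\vee(b_l')^{\mathsf T}\rho(a_l')\cdots\rho^\vee(b_1')^{\mathsf T}\rho(a_1')\big).
\]
If all the factors are paths, this is the trace of the monodromy of $V$ along a loop, hence an integer. So $\tau$ is integral on the lattice spanned by a fixed basis of $G$ consisting of such products.

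By Eq.\ \eqref{eq:weights}, applied to $V$ and $V^*$, the restriction of $\tau$ to $M_mG$ is $O(L^{m/2})$. By integrality, $\tau$ eventually vanishes on $M_{-1}G$. It is also bounded on $M_0G$. In other words, $\tau$ lies in $M_0G^*$ and is bounded modulo $M_{-1}G^*$.

Next, evaluate $\tau$ on a product of frame vectors \eqref{eq:frame} at $z=\zeta$ with $\sum k_\alpha\ge1$. Each factor acts with norm at most $L^C$. By Proposition \ref{prop:hodge}, the composition has negligible distance from $F^1\End(V_p)$, so its trace is negligible. The terms $O(u)$ in Eq.\ \eqref{eq:frame} are negligible as well. Hence $\tau\circ e^{\zeta N}$ is negligible on $F^1_\infty G$. For the dual action of $N$, this means that $e^{-\zeta N}\tau$ has negligible distance from $F_\infty^0G^*$.

Lemma \ref{lem:classes} now shows that $\tau$ is bounded and that eventually $N\tau=0$. In particular the trace along $\gamma$ is a bounded sequence of integers. Finitely many loops determine the character \cite{pr76}, and the $V_\nu$ are semisimple by (V1). This proves the first assertion. The square of the monodromy is transport from $\zeta$ to $\zeta+1$, and it acts on $G$ by $e^{\pm N}$. Since $N\tau=0$, it preserves the trace along $\gamma$. As $\gamma$ was arbitrary, the second assertion follows.
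\end{proof}

\subsection{Algebraic families}\label{subsect:global}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that the fibres have positive dimension.

\setcounter{step}{0}
\begin{step}
\emph{Reduction to curves, and proof of (i).} By Deligne's theorem \cite{de87}, each single fibre contributes finitely many local systems. For all finiteness assertions we may therefore delete finitely many points of $S$ and pass to a finite cover. General linear sections then give a family $\Sigma\to S$ of smooth connected curves, with a morphism $\Sigma\to X$ over $S$ such that $\pi_1(\Sigma_s)\to\pi_1(X_s)$ is surjective \cite[Part II, \S 5.1]{gm88}. We may assume that $S$ is affine and that $\Sigma\to S$ is a fibre bundle. Then $\pi_1(\Sigma)$ is a semidirect product of $\pi_1(\Sigma_s)$ and the free group $\pi_1(S)$.

The common kernel of all homomorphisms $\pi_1(\Sigma_s)\to\GL_n(\Z/3)$ is a characteristic subgroup of finite index. Together with $\pi_1(S)$ it defines a finite \'etale cover of $\Sigma$, by which we replace $\Sigma$. After a further finite base change, $\Sigma$ extends to a semistable family near every point of the smooth completion $\bar S$. Integral variations of rank $n$ now have trivial monodromy modulo $3$ on $\Sigma_s$, and the image of $\pi_1(\Sigma_s)$ in $\pi_1(X_s)$ has finite index. Only finitely many semisimple representations have a given restriction to a subgroup of finite index, since they all embed in the induced representation. So
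\begin{equation}\label{eq:finite}
\text{pullback to $\Sigma_s$ is finite-to-one on semisimple local systems.}
\end{equation}

Consider an infinite sequence of distinct pairs $(s_\nu,V_\nu)$, where $V_\nu$ underlies an integral variation of rank $n$ on $X_{s_\nu}$. By Deligne's theorem we may assume that the $s_\nu$ are distinct and converge in $\bar S$. By Theorem \ref{thm:compact} and \eqref{eq:finite}, infinitely many $V_\nu$ are transports, within a sector at the limit point, of a single local system $V$. This proves (i).
\end{step}

\begin{step}
\emph{The isolated points of $\NL_n$.} From now on $f$ is projective, so the $\Sigma_s$ are closed. For a fixed integral local system, the set of points of the universal cover of $S$ at which it underlies a variation is closed and analytic \cite[Theorem 12.1]{si97}. This set is therefore either discrete or everything. In the second case we call the local system \emph{persistent}. By Deligne's theorem on $X_{s_0}$ there are finitely many persistent local systems of rank $n$. They form a finite \'etale cover of $S$.

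Suppose that $\NL_n$ contains infinitely many other pairs. Step 1 yields a local system $V$ which is not persistent and which underlies a variation at points $t_\nu\to0$ of a sector. Let $V'$ be its pullback to the curves. By Theorem \ref{thm:compact}, after a base change of degree two, $V'$ is isomorphic to its transport around $t=0$. A choice of isomorphism extends $V'$ to the total space over the punctured disk. Take a smooth model, projective over the disk, whose central fibre is a reduced divisor with normal crossings. Let $\mathcal V$ be an extension of $V'$ to a vector bundle with logarithmic connection on this model \cite{de70}.

The Hodge filtrations $F_\nu$ of $\mathcal V|_{\Sigma_{t_\nu}}$ have bounded degrees. Indeed, $|\deg F^k_\nu|\le C\int|\Psi|^2$ by the Chern--Weil formula. By (V2), $\Psi$ is bounded in the hyperbolic metric, and it vanishes if the genus is at most one. So we may fix the ranks and degrees. Let $Z$ be the space of transverse filtrations by subsheaves of these ranks and degrees on the fibres. It is a closed analytic subspace of a product of relative Quot spaces, and hence is proper over the disk. Thus one irreducible component of $Z$ contains infinitely many of the points $(t_\nu,F_\nu)$. On this component the function $t$ is nonconstant, hence open.

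Fix one such $\nu$. For every $t$ near $t_\nu$ we obtain a transverse filtration of $\mathcal V|_{\Sigma_t}$ by subbundles which is close to $F_\nu$. The flat hermitian form which polarizes $F_\nu$ polarizes it too, since the fibre is compact. So $V'$ underlies a variation on $\Sigma_t$. Now scale the Higgs field of the semisimple local system $V$ on $X_t$. This gives a connected family of semisimple local systems, all with pullback $V'$. By \eqref{eq:finite} the family is constant, and so $V$ underlies a variation on $X_t$ \cite[\S 4]{si92}. This holds on an open set of parameters, so $V$ is persistent, which is a contradiction.
\end{step}

\begin{step}
\emph{Algebraicity of the two maps.} Let $S'\to S$ be a connected component of the cover of persistent local systems. It is an algebraic curve. Its maps to the two moduli spaces are analytic, so it suffices to show that they are algebraic on a Zariski open subset. We may thus assume that $S'$ is affine. Then $\pi_1(S')$ is free and fixes the class of the corresponding local system $V$, so $V$ extends to $X\times_SS'$. By \cite{de70} the extension is an algebraic flat bundle. Hence $S'\to M_{\mathrm{dR}}(X/S)$ is algebraic.

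Consider the transverse filtrations by subbundles on the fibres of this flat bundle whose associated Higgs bundle is semistable. They are parametrized by countably many schemes of finite type over $S'$, each of which maps algebraically to $M_{\mathrm{Dol}}(X/S)$. Over a given point of $S'$, all these filtrations have the same image as the Hodge filtration. Indeed, by the Rees construction that image is the limit of $\lambda\nabla$ as $\lambda\to0$ in the separated moduli space of $\lambda$-connections \cite{si97}. One of the schemes has uncountable, hence cofinite, image in $S'$. Over this image the graph of $S'\to M_{\mathrm{Dol}}(X/S)$ is constructible, and so the map is algebraic.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:divisors}]
The map $\NL_n\to S$ is proper with finite fibres \cite{de87,si97}. So $Y$ is a closed analytic subset of $S$ of smaller dimension. It is the set of points whose fibre carries an integral variation of rank $n$ that is not persistent over $S$. By Theorem \ref{thm:main}(ii), an irreducible algebraic curve in $S$ either lies in $Y$ or meets it in a finite set.

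Let $Y_1$ be the union of the components of $Y$ of codimension one. Let $\bar S$ be a smooth projective compactification, and let $D$ be an irreducible divisor in its boundary. Near a general point of $D$ choose algebraic local coordinates $(t,b)$ on a polydisk $\mathbb D\times B$, with $D=\{t=0\}$. Each disk $\mathbb D\times\{b\}$ is part of an algebraic curve. Replacing $B$ by an open subset, we may assume that no punctured disk $\mathbb D^\times\times\{b\}$ lies in $Y$. Then the number $m(b)$ of points of $Y_1$ on this punctured disk is finite.

Since $Y_1$ is a hypersurface, each of these points persists when $b$ is varied slightly, so $m$ is lower semicontinuous. By Baire's theorem $m$ is bounded on some open set, and there it attains its maximum at a point $b_0$. For $b$ near $b_0$, all points of $Y_1$ over $b$ are close to those over $b_0$. Hence $(0,b_0)$ is not in the closure of $Y_1$. By the theorems of Thullen and Remmert--Stein \cite{rs53}, the closure of a hypersurface is analytic if it is analytic at one point of every boundary divisor. So the closure of $Y_1$ in $\bar S$ is analytic, and it is algebraic by Chow's theorem.
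\end{proof}

\end{document}
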